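\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\calclayout
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rie}{\operatorname{Rie}}

\title[Flows with shocks and vacuum]{Saint-Venant and isentropic Euler flows with shocks and vacuum: global stabilization and controllability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the boundary control of the one-dimensional isentropic Euler equations, which include the Saint-Venant equations, for bounded initial data of any size. Shocks and vacuum are allowed, and the slope is arbitrary. We show that a feedback acting at one end stabilizes any state of rest of positive density globally: entropy solutions exist for all time, and the energy of each of them decays exponentially, with constants independent of the data. Slow steady flows and accelerating steady flows are stabilized from both ends. Without friction, every smooth steady state of positive density is reached exactly, in a time independent of the data. Our Lyapunov functional is the energy plus a weighted cross term, as in the work of Rodriguez \cite{Rod} on beams. The main difficulty is that the cross term must now be an entropy whose relative flux is positive on the whole state space.
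\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Irrigation canals, navigable rivers and gas pipelines are operated from their ends, through gates and valves. Much of the control theory of one-dimensional hyperbolic systems has grown out of these applications \cite{BC}. This article is about flows that start far from the desired regime.

Near a steady state, linear acoustics describes such flows well. Motions of large amplitude require the nonlinear system
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t\rho+\partial_x(\rho u)=0,\\
\partial_t(\rho u)+\partial_x(\rho u^2+p(\rho))=\rho f,
\end{cases}
\qquad f=-Z'(x)-k(\rho)u|u|,
\end{equation}
for $x\in(0,\ell)$ and $t>0$. The unknowns are the density $\rho\ge0$ and the velocity $u$. The pressure $p$ is proportional to $\rho^\gamma$ with $1<\gamma\le3$, while $Z$ is the potential of gravity and $k$ is a friction coefficient. For $\gamma=2$, with $\rho$ the water depth, these are the \emph{Saint-Venant equations}.

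Stabilizing boundary feedbacks for \eqref{eq:euler} have been known for more than twenty years, but their effect is established only for data close to the target. Large data produce shocks, supersonic zones and possibly vacuum. One then works with the entropy solutions given by compensated compactness, which are not known to be unique or to have bounded variation. To our knowledge, it has remained open whether a boundary feedback can stabilize such solutions, and whether they can be driven exactly to a steady state.

We start from the Lyapunov functional built by Rodriguez \cite{Rod} for networks of beams. It is written in the physical unknowns, and adds to the energy a product of velocities and forces, multiplied by an increasing weight $w$. The lower order terms are not small, but they do not increase the energy. They only perturb the added term, where they are absorbed once $w'>C|w|$. The weight can thus be as small as one likes.

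This last feature makes the idea usable across shocks. If the added term is an entropy, then what it gains at a shock is outweighed by the energy lost there. It remains to find an entropy whose flux controls the distance to the target at \emph{every} state.

\subsection{Our contributions}

All the results below hold for bounded measurable data, with no assumption of smallness and no positive lower bound on the initial density.
\begin{itemize}
\item Theorem \ref{thm:exist} provides global entropy solutions of the closed-loop system.
\item Theorem \ref{thm:rest} shows that one feedback makes a state of rest globally exponentially stable, for any length and slope. Near the target, the feedback may coincide with any of the classical linear dissipative laws. Theorem \ref{thm:flow} treats two classes of steady flows.
\item Theorem \ref{thm:control} gives global exact controllability to all steady states in a uniform time, in the absence of friction.
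\end{itemize}

\subsection{Outline}

Section \ref{sec:model} presents the system, the results and the literature. Section \ref{sec:entropy} collects facts on entropies and Riemann problems. Existence, stabilization and controllability are proved in Sections \ref{sec:exist}, \ref{sec:stab} and \ref{sec:control}.

\subsection{Notation}

We set $\theta=(\gamma-1)/2\in(0,1]$. For a function of $y\in[-1,1]$, the bracket $\langle\cdot\rangle$ is the average for the probability density proportional to $(1-y^2)^{(1-\theta)/(2\theta)}$. An integration by parts gives
\begin{equation}\label{eq:ibp}
\langle y\,h(y)\rangle=\frac{\theta}{1+\theta}\langle(1-y^2)h'(y)\rangle,
\quad\text{hence}\quad
\langle y^2\rangle=\frac\theta\gamma,\quad
\langle y^4\rangle=\frac{3\theta^2}{\gamma(2\gamma-1)}.
\end{equation}
The positive constants $c,C$ may change from line to line.

\section{The model and main results}\label{sec:model}

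\subsection{The model}

We assume that $Z\in C^2([0,\ell])$, and that $k\colon[0,\infty)\to[0,\infty)$ is bounded and Lipschitz. After rescaling the density, $p(\rho)=\theta^2\rho^\gamma/\gamma$. With
\[
U=(\rho,m),\quad m=\rho u,\quad F(U)=(m,\rho u^2+p),\quad S(x,U)=(0,\rho f),
\]
System \eqref{eq:euler} reads $\partial_tU+\partial_xF(U)=S(x,U)$. We write $a=\rho^\theta$. The characteristic speeds are $u\pm\theta a$ and the Riemann invariants are $u\pm a$. At the vacuum $U=0$ we set $u=0$. The sets
\[
\K(\alpha,\beta)=\{\rho\ge0,\ \alpha\rho+\rho^{1+\theta}\le m\le\beta\rho-\rho^{1+\theta}\},\qquad \K_R=\K(-R,R),
\]
are compact and convex. The first consists of the vacuum and of the states with $\alpha\le u-a\le u+a\le\beta$. An \emph{admissible datum} is a measurable function $U^0$ on $(0,\ell)$ with values in some $\K_R$.

A \emph{steady state} is a time-independent solution $V=(\rho^*,m^*)\in C^1([0,\ell])$ with $\rho^*>0$. Stars indicate quantities evaluated at $V$. The discharge $m^*$ is constant, and $V$ is \emph{at rest} if $m^*=0$.

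Each $\psi\in C^2(\R)$ generates an entropy, an entropy flux and a source \cite{LPT}:
\[
\eta_\psi=\rho\langle\psi(u+ay)\rangle,\qquad
q_\psi=\rho\langle(u+\theta ay)\psi(u+ay)\rangle,\qquad
S_\psi=\rho f\langle\psi'(u+ay)\rangle.
\]
They are continuous on each $\K_R$. Where $\rho>0$, they satisfy $\nabla q_\psi=\nabla\eta_\psi DF$ and $S_\psi=\nabla\eta_\psi\cdot S$. For a state $\bar U\ne0$, the relative pair is
\begin{align*}
\eta_\psi(U|\bar U)&=\eta_\psi(U)-\eta_\psi(\bar U)-\nabla\eta_\psi(\bar U)\cdot(U-\bar U),\\
q_\psi(U|\bar U)&=q_\psi(U)-q_\psi(\bar U)-\nabla\eta_\psi(\bar U)\cdot(F(U)-F(\bar U)).
\end{align*}
The choice $\psi(\xi)=\xi^2/2$ gives the energy, for which we omit the subscript. The distance to the target is measured by
\[
\E(t)=\int_0^\ell\eta(U(x,t)|V(x))\,dx.
\]
For $\gamma=2$, the integrand is $\frac12\rho(u-u^*)^2+\frac18(\rho-\rho^*)^2$.

A boundary condition is a set $\G$ of states allowed at an endpoint. We describe three of them at $x=\ell$. At $x=0$ we use their images under the reflection $(x,m)\mapsto(\ell-x,-m)$.

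A \emph{wall} is the set $\G=\{m=0\}$.

A \emph{transparent end} is the set of states $W$ with $q_\psi(W|V(\ell))\ge0$ for all convex $\psi$. It imposes the exterior state $V(\ell)$ in the sense of Dubois and LeFloch \cite{DL}.

A \emph{gate} applies a feedback $u=g(a)$, the target being at rest. We write $a_\ell=a^*(\ell)$.

\begin{assumption}\label{as:gate}
The function $g\colon[0,\infty)\to\R$ is continuous and nondecreasing, and:
\begin{enumerate}[label=\alph*)]
\item there are $\kappa_1,\kappa_2>0$ with $\kappa_1\le g(a)/(a-a_\ell)\le\kappa_2$ for $a\ne a_\ell$;
\item if $a_c\in(0,a_\ell)$ denotes the root of $g(a)=-\theta a$, then $g(a)^2+\theta a^2<\theta a_\ell^2$ for $a_c\le a<a_\ell$.
\end{enumerate}
\end{assumption}

Condition b) says that the injected fluid has a lower Bernoulli head than the target. Let $\Gamma=\{u=g(a),\ a\ge a_c\}$. The set $\G$ of the gate consists of $\Gamma$ and of the left states of all $1$-waves (shocks or rarefactions) that have nonnegative speeds and a right state in $\Gamma$.

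Thus the law $u=g(a)$ holds whenever the flow at the gate is subsonic. The inflow chokes when it becomes sonic, at $a=a_c$. The extra states are supersonic outflows that sweep out of the domain the wave by which the gate would act.

\begin{remark}
The classical dissipative laws make the deviation of the incoming Riemann invariant a multiple, of modulus less than $1$, of that of the outgoing one. They read $g(a)=\kappa(a-a_\ell)$ with $\kappa>0$, and satisfy Assumption \ref{as:gate} if $\kappa\le2$. For larger $\kappa$, replace $g$ on $[0,a_\ell]$ by $\max\{g,-\frac12(\theta(a_\ell^2-a^2))^{1/2}\}$. This does not alter the law near the target.
\end{remark}

\subsection{Main results}

Strong boundary traces are not available in general, so we describe boundary values by Young measures, as Szepessy \cite{Sz} did for scalar laws.

\begin{definition}\label{def:sol}
Let $\G_0,\G_\ell$ be boundary conditions. A \emph{closed-loop solution} with datum $U^0$ is a measurable function $U$ on $(0,\ell)\times(0,\infty)$ for which there are measurable families of probability measures $\nu^0_t,\nu^\ell_t$ such that:
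\begin{enumerate}[label=(\roman*)]
\item for each $T$ there is $R$ such that, for $t<T$, $U$ has values in $\K_R$ and $\nu^b_t$ is supported in the closure of $\G_b\cap\K_R$, for $b\in\{0,\ell\}$;
\item for all convex $\psi\in C^2(\R)$ and all nonnegative $\phi\in C^1_c([0,\ell]\times[0,\infty))$,
\begin{multline}\label{eq:weak}
\iint\big(\eta_\psi(U)\partial_t\phi+q_\psi(U)\partial_x\phi+S_\psi(x,U)\phi\big)\,dx\,dt+\int_0^\ell\eta_\psi(U^0)\phi(x,0)\,dx\\
\ge\int_0^\infty\Big[\phi(b,t)\int q_\psi\,d\nu^b_t\Big]_{b=0}^{b=\ell}dt.
\end{multline}
\end{enumerate}
If we drop the measures and only use functions $\phi$ vanishing near $x=0$ and $x=\ell$, we speak of an \emph{entropy solution}.
\end{definition}

The choices $\psi=\pm1$ and $\psi=\pm\xi$ give \eqref{eq:euler} in the weak sense. In particular, $U$ has a representative that is weakly-$*$ continuous in time, which we always use. An entropy solution with strong traces in $\G_0$ and $\G_\ell$ is a closed-loop solution, the measures being Dirac masses.

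\begin{theorem}[Global existence]\label{thm:exist}
Let each end be a wall, a transparent end, or a gate satisfying Assumption \ref{as:gate}. Then every admissible datum has a closed-loop solution.
\end{theorem}

No uniqueness is claimed. The decay estimates hold for all solutions.

\begin{theorem}[Global stabilization by one feedback]\label{thm:rest}
Let $V$ be a steady state at rest. Place a wall at $x=0$. At $x=\ell$, place a transparent end or a gate satisfying Assumption \ref{as:gate}. Then there is $\omega>0$, independent of the datum, such that every closed-loop solution satisfies
\begin{equation}\label{eq:decay}
\E(t)\le3\exp(-\omega t)\,\E(0)\qquad\text{for all }t\ge0.
\end{equation}
\end{theorem}

\begin{theorem}[Global stabilization of steady flows]\label{thm:flow}
Let $V$ be a steady state and let both ends be transparent. The conclusion of Theorem \ref{thm:rest} holds in each of the following cases:
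\begin{enumerate}[label=\alph*)]
\item $A^{-1}\le\rho^*\le A$ and $|m^*|\le\varepsilon$, where $A\ge1$ is arbitrary and $\varepsilon>0$ depends only on $A,\gamma,\ell,Z,k$;
\item $k$ is constant and $(u^*)'>0$ on $[0,\ell]$.
\end{enumerate}
\end{theorem}

Case b) contains every subsonic flow with $m^*\neq0$ in a horizontal pipe with constant friction $k>0$. Indeed, $(u^*)'=k|u^*|^3/((\theta a^*)^2-(u^*)^2)$ for such flows.

In the last statement, as in \cite{BrC,Gl}, the controls are implicit: they are the boundary values of the solution at both ends.

\begin{theorem}[Global exact controllability]\label{thm:control}
Let $k=0$ and let $V$ be any steady state. There is $T_*>0$ such that every admissible datum has an entropy solution with $U(\cdot,t)=V$ for all $t\ge T_*$.
\end{theorem}

\subsection{Brief state of the art}

Boundary stabilization of quasilinear systems goes back to Greenberg and Li \cite{GL}. For canals, Coron, d'Andr\'ea-Novel and Bastin first used the energy as a nonstrict Lyapunov function \cite{CAB99}, and then introduced exponentially weighted functionals \cite{CAB07}. Networks are treated in \cite{dH,LS}. Hayat and Shang \cite{HS} cover subsonic steady states with general source terms, and \cite{BCHS} deals with piecewise smooth perturbations of a hydraulic jump. These results are local, in $C^1$ or $H^2$; see also \cite{BC}.

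For entropy solutions of systems, Coron, Ervedoza, Ghoshal, Glass and Perrollaz \cite{CEGGP} obtain feedback stabilization of $2\times2$ conservation laws with positive speeds, for data small in $BV$. Bressan and Coclite \cite{BrC} prove open-loop stabilization for small variation, and show that exact controllability may fail. Glass \cite{Gl} proves exact controllability of \eqref{eq:euler} with $f=0$, for data of small variation away from vacuum. His use of a strong shock to make the flow supersonic inspired Section \ref{sec:control}. Gugat and Leugering \cite{GuL} join distant steady states by classical solutions. The large-data control results known to us concern other equations, such as scalar laws \cite{Pe} and Temple systems \cite{AC}.

Without control, large periodic solutions of the homogeneous system decay, by an argument of Chen and Frid \cite{CF} that gives no rate. Pan and Zhao \cite{PZ} obtain exponential decay when a linear damping acts on the whole interval.

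The relative energy is due to Dafermos and DiPerna; see \cite{Da}. Lions, Perthame and Tadmor \cite{LPT} observed that an odd generator $\psi$ can have a positive flux, and used this to gain integrability; see also \cite{CP}. Here we need more: the \emph{relative} flux must be positive at every state other than the target. This is the object of Lemmas \ref{lem:cubic} and \ref{lem:cross}.

\section{Entropies and boundary Riemann problems}\label{sec:entropy}

\subsection{The entropies}

Along a line segment in $\{\rho>0\}$, with dots denoting derivatives, the second derivative of $\rho(u+ay)$ is $\frac{1+\theta}{\theta}y\rho\dot a^2/a$. Hence, by \eqref{eq:ibp},
\[
\ddot\eta_\psi=\rho\big\langle\psi''(u+ay)\big[(\dot u+\dot ay)^2+(1-y^2)\dot a^2\big]\big\rangle.
\]
So $\eta_\psi$ is convex when $\psi$ is, the energy is strictly convex, and
\begin{equation}\label{eq:dom}
|\eta_\psi(U|\bar U)|\le\|\psi''\|_\infty\,\eta(U|\bar U).
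\end{equation}
By weak lower semicontinuity, \eqref{eq:weak} can be stopped at any time $T$, with the extra term $-\int\eta_\psi(U(x,T))\phi(x,T)\,dx$ on the left. Solutions can therefore be concatenated in time.

With $v=u-\bar u$, direct computations give
\begin{align}
\eta(U|\bar U)&=\tfrac12\rho v^2+I,\qquad I=\int_{\bar\rho}^{\rho}(\rho-r)\frac{p'(r)}{r}\,dr,\label{eq:eta}\\
q(U|\bar U)&=\bar u\,\eta(U|\bar U)+\tfrac12\rho v\big(v^2+\theta(a^2-\bar a^2)\big)
=u\,\eta(U|\bar U)+v(p-\bar p).\label{eq:q}
\end{align}
These formulas extend to $\bar U=0$, where they give $\eta(U)$ and $q(U)$. The ratio $\rho(a-\bar a)^2/I$ depends only on $\rho/\bar\rho$, and has finite limits at $0$, $1$ and $\infty$. There is thus a constant $C_0=C_0(\gamma)$ with
\begin{equation}\label{eq:C0}
\rho|v||a-\bar a|\le C_0\,\eta(U|\bar U).
\end{equation}
It follows from \eqref{eq:q} that
\begin{equation}\label{eq:speed}
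|q(U|\bar U)|\le(3+C_0)R\;\eta(U|\bar U)\qquad\text{for }U,\bar U\in\K_R.
\end{equation}

\subsection{Known results on the homogeneous system}

Let $f=0$. We use the classical solution $\Rie(U,M)(x/t)$ of the Riemann problem with left state $U$ and right state $M$; see \cite{Ch,Da}. It consists of a $1$-wave and a $2$-wave, separated by a constant state or by vacuum. It satisfies the entropy inequalities for all convex $\psi$, and stays in any $\K(\alpha,\beta)$ containing $U$ and $M$. If $U,M\in\K_R$, its wave speeds lie in $[-R,R]$.

The right states of the $1$-waves issued from $U\ne0$ form the graph $u=u_1(a)$ of a continuous function decreasing to $-\infty$. On this graph, $u+a$ does not exceed its value at $U$. The left states of the $2$-waves ending at $M\neq0$ form an increasing graph, and those of lower density than $M$ correspond to rarefactions.

We also use the following theorem \cite{Di,Ch,LPT,LPS}.

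\begin{theorem}[DiPerna; Chen; Lions, Perthame, Souganidis, Tadmor]\label{thm:known}
Let $f=0$.
\begin{enumerate}[label=\alph*)]
\item Every measurable $U^0\colon\R\to\K(\alpha,\beta)$ has an entropy solution on $\R\times(0,\infty)$ with values in $\K(\alpha,\beta)$.
\item Let $U_n$ be measurable functions from an open subset of $\R^2$ to $\K_R$. If $\partial_t\eta_\psi(U_n)+\partial_xq_\psi(U_n)$ is relatively compact in $H^{-1}_{\rm loc}$ for each $\psi\in C^2(\R)$, then a subsequence converges almost everywhere.
\end{enumerate}
\end{theorem}

\subsection{The boundary Riemann problem}

\begin{lemma}\label{lem:brp}
For each of the three boundary conditions $\G$ at $x=\ell$, there is $R_0$ with the following property. If $R\ge R_0$ and $U\in\K_R$, there is $M\in\K_R$ such that $W=\Rie(U,M)(0^+)$ belongs to $\G$.
\end{lemma}

\begin{proof}
For a wall, take $M=(\rho,-m)$. By symmetry, $W$ is at rest or is the vacuum.

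For a transparent end, take $M=V(\ell)$. Integrating the entropy inequality over $\{x>0,\ 0<t<1\}$ gives, for convex $\psi$,
\[
q_\psi(W|M)\ge\int_0^\infty\eta_\psi(\Rie(U,M)(x)|M)\,dx\ge0.
\]

For a gate, choose $R_0$ so that $\K_{R_0}$ contains the arc $a_c\le a\le a_\ell$ of $\Gamma$. Suppose first that $U=0$ or $u_1(a_c)<g(a_c)$. Let $M$ be the endpoint $a=a_c$ of $\Gamma$. The $2$-wave is then a rarefaction, whose largest speed is $g(a_c)+\theta a_c=0$. Hence $W=M$.

Otherwise the graph of $u_1$ meets $\Gamma$ at a state $M$, and $\Rie(U,M)$ is a single $1$-wave. Either $W=M$, or $W$ is joined to $M$ by a $1$-wave with nonnegative speeds. In both cases $W\in\G$. Finally, either $M$ lies on the above arc, or $u_M\ge0$ and $|u_M|+a_M\le u_U+a_U\le R$.
\end{proof}

\section{Proof of Theorem \ref{thm:exist}}\label{sec:exist}

By concatenation, it suffices to work on a bounded interval $[0,T]$. Choose $R_1$ such that $U^0$ has values in $\K_{R_1}$ and $R_1\geq R_0$ for both ends. Set $R=R_1+T\|Z'\|_\infty$ and $\Lambda=(3+C_0)R$.

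\subsubsection*{Step 1: Approximate solutions}
Let $\tau=T/n$ with $n$ large, and $t_i=i\tau$. We obtain $U^{i+1}$ from $U^i$ in three operations.
\begin{enumerate}[label=(\alph*)]
\item At each point where $\rho>0$, let $u$ follow the equation $\dot u=f$ for a time $\tau$, with $\rho$ and $x$ fixed.
\item On $(0,3\Lambda\tau)$ and $(\ell-3\Lambda\tau,\ell)$, replace the result by its averages $\bar U_0$ and $\bar U_\ell$. Extend it to $\R$ by these constants.
\item Solve the homogeneous system on $(t_i,t_{i+1})$ by Theorem \ref{thm:known}~a). By \eqref{eq:speed} and the relative energy inequality on trapezoids, the solution equals $\bar U_\ell$ for $x>\ell-2\Lambda\tau$. For $x>\ell-\Lambda\tau$, replace it by $\Rie(\bar U_\ell,M)(\frac{x-\ell}{t-t_i})$, with $M$ given by Lemma \ref{lem:brp}. Do the same at $x=0$.
\end{enumerate}
The pieces agree where they are glued. Call $U_\tau$ the resulting function on $(0,\ell)$, and $U^{i+1}$ its weak trace at $t_{i+1}$. Operation (a) increases $|u|+a$ by at most $\tau\|Z'\|_\infty$. Operations (b) and (c) preserve each $\K_{R'}$ with $R'\ge R_1$. So $U_\tau$ has values in $\K_R$. Lemma \ref{lem:brp} also provides boundary states $W^b_\tau(t)\in\G_b\cap\K_R$, constant on each time step.

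Fix $\psi$ and $\phi$ as in \eqref{eq:weak}, with $\phi$ vanishing for $t\geq T$. Operation (a) changes $\eta_\psi$ by $\tau S_\psi(x,U^i)+O(\tau^2)$. Operation (b) increases $\int\eta_\psi\phi\,dx$ by at most $O(\tau^2)$, by Jensen's inequality. During (c), the entropy inequality holds with boundary fluxes $q_\psi(W^b_\tau)$.

Summing over $i$, we find that $U_\tau$ satisfies \eqref{eq:weak} up to $O(\tau)$, with two changes. The measure $\nu^b_t$ is the Dirac mass at $W^b_\tau(t)$. The source is evaluated at the function $\hat U_\tau$ equal to $U^{i+1}$ on $(t_i,t_{i+1})$.

\subsubsection*{Step 2: Compactness}
On a compact subset of $(0,\ell)\times(0,T)$, operation (b) plays no role for small $\tau$. There, for convex $\psi$, the distribution $\partial_t\eta_\psi(U_\tau)+\partial_xq_\psi(U_\tau)$ is the sum of a nonpositive measure and of a measure of bounded mass coming from (a). It is also bounded in $W^{-1,\infty}$. Testing with a cutoff shows that it is locally bounded as a measure. It is thus relatively compact in $H^{-1}_{\rm loc}$, by Murat's lemma \cite{Mu}.

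Every $\psi\in C^2(\R)$ is a difference of convex $C^2$ functions. By Theorem \ref{thm:known}~b), a subsequence of $U_\tau$ converges almost everywhere to some $U$. Along a further subsequence, $W^b_\tau$ generates a Young measure $\nu^b_t$, supported in the closure of $\G_b\cap\K_R$.

\subsubsection*{Step 3: The source term}
Let $0\le\phi\in C^1_c(0,\ell)$. For almost every $t\in(t_i,t_{i+1})$, the equations and the energy inequality in (c) give
\[
\int\phi\,\big(U^{i+1}-U_\tau(t)\big)\,dx=O(\tau),\qquad
\int\phi\,\big(\eta(U^{i+1})-\eta(U_\tau(t))\big)\,dx\le C\tau.
\]
Any Young measure generated by $\hat U_\tau$ therefore has barycenter $U$ and mean energy at most $\eta(U)$. By strict convexity, it is a Dirac mass. Hence $\hat U_\tau\to U$ in $L^1$, and \eqref{eq:weak} follows in the limit. \qed

\begin{remark}\label{rem:region}
Suppose that $k=0$, that both ends are transparent, and that $U^0$, $V(0)$, $V(\ell)$ lie in $\K(\alpha,\beta)$. Operation (a) shifts $u$ by at most $\tau\|Z'\|_\infty$, so the solution just built lies in $\K(\alpha-t\|Z'\|_\infty,\beta+t\|Z'\|_\infty)$ at time $t$.
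\end{remark}

\section{Proof of Theorems \ref{thm:rest} and \ref{thm:flow}}\label{sec:stab}

\subsection{Strategy and observations}

Let $U$ be a closed-loop solution. Test the balances of mass and momentum with $\phi\nabla\eta_\psi(V)$ and subtract them from \eqref{eq:weak}. Use also that the derivative of $q_\psi(V)-\nabla\eta_\psi(V)\cdot F(V)$ is $-(\nabla\eta_\psi(V))'\cdot F(V)$. We find that \eqref{eq:weak} remains true when $\eta_\psi$, $q_\psi$, $S_\psi$ are replaced by $\eta_\psi(\cdot|V)$, $q_\psi(\cdot|V)$ and
\begin{equation}\label{eq:P}
P_\psi(x,U)=S_\psi(x,U)-\nabla\eta_\psi(V)\cdot S(x,U)-(\nabla\eta_\psi(V))'\cdot(F(U)-F(V)).
\end{equation}
We call this the \emph{relative inequality}.

For the energy, $\nabla\eta(V)=(\frac\theta2(a^*)^2-\frac12(u^*)^2,u^*)$. With $v$ and $I$ as in \eqref{eq:eta} for $\bar U=V$, the steady equations give
\begin{equation}\label{eq:PE}
P=-(u^*)'\big(\rho v^2+(\gamma-1)I\big)-\rho v\big(k(\rho)u|u|-k(\rho^*)u^*|u^*|\big).
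\end{equation}
At rest, $P=-k(\rho)\rho|u|^3\le0$, whatever the slope. The energy is then nonincreasing, but this gives no exponential decay. We look for an odd generator $\chi$ such that $\chi''$ is bounded and $q_\chi(U|V)$ dominates both $\eta(U|V)$ and $|P_\chi|$.

\subsection{Lemmas}

We first try the cubic generator $\xi^3/6$, and denote its entropy pair by $(\zeta,j)$. Let $e=\theta a^2/(2\gamma)$ be the specific internal energy, so that $p=(\gamma-1)\rho e$. By \eqref{eq:ibp},
\[
\zeta=\rho u\Big(\frac{u^2}6+e\Big),\qquad
j=\frac{\rho u^4}6+\frac{\gamma+1}2\rho u^2e+\frac{\gamma}{2\gamma-1}\,pe.
\]
If $V$ is at rest, then $\nabla\zeta(V)=(0,e^*)$ and $\zeta(U|V)=\rho u(u^2/6+e-e^*)$. To leading order this is $u(p-p^*)/\gamma$, a product of velocity and force as in \cite{Rod}.

Let $J(\pi)$ be the value of $j$ at the state of rest with pressure $\pi$. It is a positive multiple of $\pi^{(2\gamma-1)/\gamma}$, so it is strictly convex, and $J'(p^*)=e^*$.

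\begin{lemma}\label{lem:cubic}
There is $c_\gamma>0$ such that, for $V$ at rest and every state $U$,
\[
j(U|V)\ge c_\gamma\,\rho u^2e+J(\Pi)-J(p^*)-J'(p^*)(\Pi-p^*),\qquad\Pi=\rho u^2+p.
\]
In particular, $j(U|V)>0$ for $U\ne V$, and $j(\cdot|V)$ has a positive definite Hessian at $V$.
\end{lemma}

\begin{proof}
We must show that $j(U)-J(\Pi)\ge c_\gamma\rho u^2e$, and may assume $\rho>0$. With $z=\rho u^2/p$, we have $j(U)-J(\Pi)=pe\,G(z)$, where
\[
G(z)=\frac{\gamma-1}6z^2+\frac{\gamma+1}2z+\frac{\gamma}{2\gamma-1}\Big(1-(1+z)^{\frac{2\gamma-1}{\gamma}}\Big).
\]
The weighted inequality of arithmetic and geometric means gives
\[
(1+z)^{\frac{\gamma-1}\gamma}
=\Big(\frac{\gamma(1+z)}3\Big)^{\frac{\gamma-1}\gamma}\Big(\Big(\frac3\gamma\Big)^{\gamma-1}\Big)^{\frac1\gamma}
\le\frac{\gamma-1}3(1+z)+3^{\gamma-1}\gamma^{-\gamma}.
\]
Hence $G'\ge c_\gamma:=(\gamma+5)/6-3^{\gamma-1}\gamma^{-\gamma}$. This constant is positive. Indeed, $\gamma\log\gamma\ge\gamma-1$ and $\gamma\le3$ imply
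\[
\log(3^{\gamma-1}\gamma^{-\gamma})\le(\gamma-1)(\log3-1)<\frac{\gamma-1}8\le\frac{\gamma-1}{\gamma+5}\le\log\frac{\gamma+5}6.
\]
Since $G(0)=0$, we get $G(z)\ge c_\gamma z$, as required.
\end{proof}

The second derivative of $\xi^3/6$ is unbounded, which would make the decay rate depend on the datum. So we truncate. For $R\ge1$, define
\[
\chi(0)=\chi'(0)=0,\qquad\chi''(\xi)=\max\{-R,\min\{\xi,R\}\}.
\]
Then $(\eta_\chi,q_\chi)=(\zeta,j)$ on $\K_R$. We write $r=|u|+a$ and set
\[
N(U|V)=\begin{cases}|U-V|^2&\text{if }U\in\K_R,\\ 1+\rho r^3&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:cross}
Let $A\ge1$. There are $R,C_1\ge1$ and $\varepsilon_0>0$ with the following property. Every steady state with $A^{-1}\le\rho^*\le A$ and $|m^*|\le\varepsilon_0$ has values in $\K_{R/2}$, and for all $x$ and all states $U$,
\begin{gather*}
C_1^{-1}N(U|V)\le q_\chi(U|V)\le C_1N(U|V),\\
\eta(U|V)\le C_1N(U|V),\qquad |P_\chi(x,U)|\le C_1N(U|V).
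\end{gather*}
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the set of states with $A^{-1}\le\rho\le A$ and $|m|\le1$. We take $R$ large enough for $\mathcal V\subset\K_{R/2}$, and $\varepsilon_0\le1$.

\emph{Lower bound outside $\K_R$.} Let $r>R$. As $q_\chi$ is even in $u$, we may bound it assuming $u\ge0$. Since $\chi$ is odd, \eqref{eq:ibp} gives
\[
q_\chi(U)=\rho u\int_0^u\langle\chi'(\xi+ay)\rangle\,d\xi+\frac{\theta^2}{1+\theta}\rho a^2\big\langle(1-y^2)\chi'(u+ay)\big\rangle.
\]
We have $\chi'(\xi)\ge\frac12|\xi|\min\{|\xi|,R\}$. So the integrands are nonnegative, and $\chi'(\xi+ay)\ge Rr/8$ for $\xi\ge u/2$ and $y\ge1/2$. Hence $q_\chi(U)\ge cR\rho r^3$, where $c$ depends only on $\gamma$.

For $V\in\mathcal V$ we have $|\nabla\zeta(V)\cdot F(U)|\le C\rho r^3$, with $C$ independent of $R$. We fix $R$ so large that $cR\ge C+1$. Then
\begin{equation}\label{eq:outside}
q_\chi(U|V)=q_\chi(U)-\nabla\zeta(V)\cdot F(U)+j(0|V)\ge\rho r^3+j(0|V).
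\end{equation}

\emph{Lower bound on $\K_R$.} The function $j(U|V)$ is continuous on $\K_R\times\mathcal V$. It is smooth near the diagonal, and vanishes there together with its gradient in $U$. By Lemma \ref{lem:cubic} and compactness, $j(U|V)\ge c|U-V|^2$ on $\K_R$ if $|m^*|\le\varepsilon_0$ and $\varepsilon_0$ is small. In particular $j(0|V)\ge c$, which completes the bound \eqref{eq:outside}.

\emph{Upper bounds.} A steady state satisfies
\begin{equation}\label{eq:steady}
\big((\theta a^*)^2-(u^*)^2\big)(\rho^*)'=\rho^*f^*,
\end{equation}
so $V'$ is uniformly bounded if $\varepsilon_0$ is small. Outside $\K_R$, the bound $|\chi'(\xi)|\le R|\xi|$ shows that $\eta(U|V)$, $q_\chi(U|V)$ and $P_\chi$ are $O(1+\rho r^3)$. On $\K_R$ they are bounded, and the first two are $O(|U-V|^2)$ near $V$. By \eqref{eq:P},
\[
P_\chi=D^2\zeta(V)[U-V,S(x,V)]-D^2\zeta(V)[V',DF(V)(U-V)]+O(|U-V|^2).
\]
The two explicit terms cancel, because $D^2\zeta\,DF$ is symmetric and $DF(V)V'=S(x,V)$.
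\end{proof}

\begin{lemma}\label{lem:gate}
In the setting of Lemma \ref{lem:cross}, let $V$ be at rest and let $\G$ be a gate satisfying Assumption \ref{as:gate}. Then $q(W|V(\ell))\ge cN(W|V(\ell))$ for all $W\in\G$.
\end{lemma}

\begin{proof}
Write $\rho,u,a,p$ for the values at $W$, and $q,N$ for the two quantities to be compared. By \eqref{eq:q},
\[
2q=\rho u\big(u^2+\theta(a^2-a_\ell^2)\big).
\]

Let $W\in\Gamma$. If $a\ge a_\ell$, then $2q\ge\theta\kappa_1\rho(a-a_\ell)^2(a+a_\ell)$. If $a_c\le a\le a_\ell$, then $q\ge c(a-a_\ell)^2$. This follows from Assumption \ref{as:gate}~a) near $a_\ell$, and from b) and compactness elsewhere. As $|u|\le\kappa_2|a-a_\ell|$, both bounds give $q\ge cN$.

Now let $W$ be joined to $M\in\Gamma$ by a nontrivial $1$-wave with nonnegative speeds. Then $u\ge\theta a$, so $N\le C(1+\rho u^3)$. Moreover, either $u^2\ge2\theta a_\ell^2$ and $\rho u^3\le4q$, or $W$ lies in a fixed set $\K_{R'}$. It therefore suffices to prove that $q\ge c$.

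If the wave is a rarefaction, then $u_M\ge\theta a_M>0$. Hence $a\ge a_M>a_\ell$, and $2q\ge\rho u^3\ge c$.

If it is a shock of speed $\sigma\ge0$, set $v=u-\sigma$ and $v_M=u_M-\sigma$. The Rankine--Hugoniot relations, the Lax condition and the energy inequality give
\begin{gather*}
\mu:=\rho v=\rho_Mv_M>0,\qquad\rho v^2+p=\rho_Mv_M^2+p_M,\\
v>\theta a,\qquad v^2+\theta a^2\ge v_M^2+\theta a_M^2.
\end{gather*}
Thus $u_M>0$ and $a_M>a_\ell$. Since $p\le\rho v^2$, we get $\rho v^2\ge p_M/2\ge c$. Also,
\[
2q\ge\mu(v^2+\theta a^2-\theta a_\ell^2)\ge\mu v_M^2=\mu^3/\rho_M^2.
\]
If $v^2\ge2\theta a_\ell^2$, the first inequality gives $2q\ge\rho v^3/2\ge c$. Otherwise $v$ is bounded, hence so are $a$ and $a_M$. Then $\mu=\rho v^2/v\ge c$, and the last expression is at least $c$.
\end{proof}

\subsection{The Lyapunov functional}

\begin{proof}[Proof of Theorems \ref{thm:rest} and \ref{thm:flow}]
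We first treat Theorem \ref{thm:rest} and Theorem \ref{thm:flow}~a) together. Take $A$ with $A^{-1}\le\rho^*\le A$, and $R,C_1,\varepsilon_0$ from Lemma \ref{lem:cross}.

\subsubsection*{Step 1: Ansatz}
For $w\in C^1([0,\ell])$ with $w(0)=0$ and $0\le w\le1/(2R)$, let
\[
\mathcal L(t)=\int_0^\ell\big(\eta(U|V)-w(x)\,\eta_\chi(U|V)\big)\,dx.
\]
By \eqref{eq:dom}, $\frac12\E\le\mathcal L\le\frac32\E$. The generator of the integrand is
\[
\tfrac12\xi^2-w\chi=(1-Rw)\,\tfrac12\xi^2+Rw\,\big(\tfrac12\xi^2-\chi/R\big),
\]
a combination of two convex functions with nonnegative coefficients. We apply the relative inequality to each of them, including its coefficient in the test function, and add the results. This gives, in the sense of distributions and with initial value $\mathcal L(0)$,
\begin{multline}\label{eq:dL}
\frac{d\mathcal L}{dt}\le\int_0^\ell\big(P-w'q_\chi(U|V)-wP_\chi\big)\,dx\\
+\int q(\cdot|V(0))\,d\nu^0_t-\int\big(q-w(\ell)q_\chi\big)(\cdot|V(\ell))\,d\nu^\ell_t.
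\end{multline}

\subsubsection*{Step 2: Choice of the weight}
We take $w(x)=\delta(\exp(C_1^2x)-1)$ with $\delta>0$. By Lemma \ref{lem:cross},
\[
w'q_\chi(U|V)+wP_\chi\ge(C_1^{-1}w'-C_1w)N(U|V)=C_1\delta N(U|V)\ge\delta\,\eta(U|V).
\]

\subsubsection*{Step 3: Boundary terms}
The term at $x=0$ in \eqref{eq:dL} is nonpositive. For a wall with $V$ at rest it vanishes, by \eqref{eq:q}. For a transparent end this holds by definition.

At $x=\ell$, the integrand is nonnegative on $\G_\ell$ if $w(\ell)$ is small. For a transparent end, this is because $\frac12\xi^2-w(\ell)\chi$ is convex. For a gate, it follows from Lemmas \ref{lem:cross} and \ref{lem:gate}. These inequalities extend to the supports of the measures by continuity. We fix $\delta$ small enough for this step and for $w\le1/(2R)$.

\subsubsection*{Step 4: Decay}
At rest, $P\le0$. In Theorem \ref{thm:flow}~a), \eqref{eq:steady} gives $|u^*|+|(u^*)'|\le C\varepsilon$. Since $u\mapsto u|u|$ is increasing, the friction term in \eqref{eq:PE} is at most
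\[
\rho|v|\,|k(\rho)-k(\rho^*)|(u^*)^2\le C\varepsilon^2\eta(U|V),
\]
where we used that $k$ is bounded and Lipschitz. So $P\le\frac\delta2\eta(U|V)$ if $\varepsilon\le\varepsilon_0$ is small. In both cases,
\[
\frac{d\mathcal L}{dt}\le-\frac\delta2\,\E\le-\frac\delta3\,\mathcal L.
\]
This proves \eqref{eq:decay} with $\omega=\delta/3$ for almost every $t$, and then for all $t$ by weak lower semicontinuity of $\E$.

Theorem \ref{thm:flow}~b) needs no cross term. There, \eqref{eq:PE} gives $P\le-(\gamma-1)(u^*)'\eta(U|V)$, and the boundary terms of the energy are nonpositive. So \eqref{eq:decay} holds with $\omega=(\gamma-1)\min(u^*)'$.
\end{proof}

\section{Proof of Theorem \ref{thm:control}}\label{sec:control}

\subsection{Strategy and lemmas}

Here $k=0$, and we extend $Z$ to a compactly supported $C^2$ function on $\R$. We flush out the initial fluid with a dense and fast stream, let the domain empty, and then fill it behind a shock. The first lemma shows that such a stream carries the relative energy forward, even through fluid that moves backward.

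\begin{lemma}\label{lem:flush}
Let $U_1$ be the state with $a=1$ and $u=C_0+2$, and let $\beta=2(C_0+3)$. There are $\varepsilon_1,\delta_1>0$ such that
\[
q(U|\bar U)\ge\delta_1\eta(U|\bar U)\qquad\text{if }U\in\K(-\varepsilon_1,\beta)\text{ and }|\bar U-U_1|\le\varepsilon_1.
\]
\end{lemma}

\begin{proof}
Write $q,\eta$ for the relative quantities, and let $\rho>0$. If $\rho\le\bar\rho$ and $v\ge0$, then \eqref{eq:q} and \eqref{eq:C0} give $q\ge(\bar u-C_0\bar a)\eta$. If $\rho\le\bar\rho$ and $v\le0$, the last expression in \eqref{eq:q} gives $q\ge u\eta$.

If $\rho>\bar\rho$, the convexity of $p$ yields $\rho-r\ge(p(\rho)-p(r))/(\theta a)^2$ in \eqref{eq:eta}. Therefore
\[
\eta>\frac{\rho v^2}2+\frac{(p-\bar p)^2}{2\rho(\theta a)^2}\ge\frac{|v|(p-\bar p)}{\theta a},
\]
and $q>(u-\theta a)\eta\ge(u-a)\eta$. Finally, at $U=0$ we have $q=\bar u\bar p$.

These bounds show that $q\ge\eta$ when $U$ and $\bar U$ are both close to $U_1$. They also show that $q(U|U_1)>0$ on $\K(0,\beta)\setminus\{U_1\}$. The compact sets $\K(-\varepsilon_1,\beta)$ decrease to $\K(0,\beta)$ as $\varepsilon_1\to0$, so the lemma follows by continuity.
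\end{proof}

The second lemma, proved in Appendix \ref{app:jet}, supplies fast classical flows with prescribed values along a curve.

\begin{lemma}\label{lem:jet}
For every $B\ge1$ there is $s_0$ such that the following holds for $s\ge s_0$. Let $\sigma\in C^2(\R)$ and $\mathsf u,\mathsf a\in C^1(\R)$ satisfy
\[
\|\dot\sigma\|_{C^1}+\|\mathsf u\|_{C^1}+\|\mathsf a\|_{C^1}\le B,\qquad\mathsf a\ge0,\qquad\mathsf u-\mathsf a\ge1/B.
\]
Then \eqref{eq:euler} has a $C^1$ solution in the strip $|x-\sigma(t)|\le2\ell$, with $u$ and $a$ bounded, such that $(u,a)=s(\mathsf u(t),\mathsf a(t))$ on the curve $x=\sigma(t)$. Its values at time $t$ depend only on the data on $[t-1,t+1]$. If $\mathsf a$ vanishes on that interval, the solution is the vacuum at time $t$.
\end{lemma}

\subsection{Construction of the solution}

\begin{proof}[Proof of Theorem \ref{thm:control}]
By reflection, we may assume that $m^*\le0$.

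\subsubsection*{Step 1: Flushing}
Apply Lemma \ref{lem:jet} with $\sigma=0$ and the constant data $(\mathsf u,\mathsf a)=(C_0+2,1)$. We get a steady state $V_s$. Its Riemann invariants solve $(u\pm a)'=-Z'/(u\pm\theta a)$, so $(u,a)/s\to(C_0+2,1)$ uniformly on $[0,\ell]$ as $s\to\infty$.

Let $U$ be the solution with datum $U^0$ built in Section \ref{sec:exist}, both ends being transparent for $V_s$. For $s$ large, depending on $U^0$, Remark \ref{rem:region} shows that $U$ has values in $\K(-s\varepsilon_1,s\beta)$ for $t\le1$. The ratio $q/\eta$ is homogeneous of degree one in $(u,a,\bar u,\bar a)$. Lemma \ref{lem:flush} therefore gives $q(U|V_s)\ge s\delta_1\eta(U|V_s)$. We fix $s$ so large that also $s\delta_1>2\ell$.

By \eqref{eq:PE}, $P\le C\eta(U|V_s)$. For any $\lambda>0$, the relative inequality with weight $\exp(-\lambda x)$ then yields
\[
\int_0^\ell\eta(U(t)|V_s)\,dx\le\exp\big(Ct+\lambda(\ell-s\delta_1t)\big)\int_0^\ell\eta(U^0|V_s)\,dx,\qquad t\le1.
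\]
Letting $\lambda\to\infty$, we obtain $U(\cdot,1)=V_s$.

\subsubsection*{Step 2: Emptying}
Apply Lemma \ref{lem:jet} with the same $s$, with $\sigma=0$ and $\mathsf u=C_0+2$, and with a nonincreasing $\mathsf a$ equal to $1$ for $t\le2$ and to $0$ for $t\ge3$. This profile is fixed beforehand, so we may assume $s\ge s_0$. The solution equals $V_s$ at $t=1$ and the vacuum at $t=4$.

\subsubsection*{Step 3: Filling}
This step does not involve $U^0$, and $s$ now denotes a new large parameter. Define
\[
\rho_-=s^{-2},\qquad
\mu(x)=\Big(\frac{p^*(x)-p(\rho_-)}{s^2-1/\rho^*(x)}\Big)^{1/2},\qquad
d=u^*-\frac{\mu}{\rho^*},\qquad u_-=d+s^2\mu.
\]
Then $\rho_-(u_--d)=\rho^*(u^*-d)=\mu>0$ and $\mu^2/\rho_-+p(\rho_-)=\mu^2/\rho^*+p^*$. Since $\rho_-<\rho^*$, the state with density $\rho_-$ and velocity $u_-(x)$ is joined to $V(x)$ by an admissible $1$-shock of speed $d(x)<0$.

Let $\dot\sigma=d(\sigma)$ with $\sigma(6)=\ell$. This curve reaches $x=0$ at a finite time $T_*$. On $[6,T_*]$, set $\mathsf u=u_-(\sigma)/s$ and $\mathsf a=s^{-1-2\theta}$. As $s\to\infty$, the function $d$ stays bounded in $C^1([0,\ell])$, and $u_-/s\to\sqrt{p^*}$ in the same space. We can thus extend $\sigma,\mathsf u,\mathsf a$ to $\R$ so that the hypotheses of Lemma \ref{lem:jet} hold with $B$ independent of $s$. We do so with $\ell\le\sigma\le2\ell$ for $t\le6$, and $\mathsf a=0$ for $t\le5$.

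Fix $s\ge s_0$. For $4\le t\le T_*$, let $U$ be the solution of Lemma \ref{lem:jet} where $x<\sigma(t)$, and let $U=V$ where $x>\sigma(t)$. For $t\ge T_*$, let $U=V$. This is an entropy solution, and it equals the vacuum at $t=4$. We concatenate the three pieces. The time $T_*$ does not depend on $U^0$.
\end{proof}

\section{Conclusion}

We have shown that boundary stabilization and exact controllability of \eqref{eq:euler} do not require the data to be small, regular or free of vacuum. The functional of \cite{Rod} survives shocks once its cross term is completed into an entropy, and Lemma \ref{lem:cubic} turns its local coercivity into a global one.

Several cases are not covered. The feedback theorems leave out steady flows that are neither slow nor accelerating, as well as targets with dry zones. The friction coefficient is bounded, so the laws of Ch\'ezy and Manning have to be regularized at small depth. Theorem \ref{thm:control} uses both ends and excludes friction, and its time $T_*$ is not claimed to be optimal. Whether large solutions can be controlled exactly from one end, the other being a wall, remains open.

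\appendix

\section{Proof of Lemma \ref{lem:jet}}\label{app:jet}

We solve the diagonal system
\[
\partial_t(u\pm a)+(u\pm\theta a)\partial_x(u\pm a)=-Z'(x)
\]
sideways. Put $X=(x-\sigma(t))/s$ and $(u,a)=s(\tilde u,\tilde a)(X,t)$. The system becomes
\[
\Big(\tilde u\pm\theta\tilde a-\frac{\dot\sigma}s\Big)\partial_X(\tilde u\pm\tilde a)+\partial_t(\tilde u\pm\tilde a)=-\frac1sZ'(\sigma(t)+sX),
\]
with data $(\mathsf u,\mathsf a)$ at $X=0$. For large $s$, the coefficients of $\partial_X$ are at least $1/(2B)$ near the range of the data. The coefficients, the source and the data are bounded in $C^1$ uniformly in $s$.

We apply the local existence theorem for diagonal quasilinear systems \cite{LY}, with $X$ as the evolution variable. It gives a unique $C^1$ solution for $|X|\le X_0$. The number $X_0>0$, the $C^1$ norm and the propagation speeds are controlled independently of $s$. For large $s$, the region $|X|\le2\ell/s$ is covered, and its domains of dependence have length $O(1/s)$ in $t$.

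Subtracting the two equations gives $\partial_ta+u\partial_xa=-\theta a\,\partial_xu$. So the sign of $a$, and its vanishing, are preserved along particle paths. These cross the strip in a time $O(1/s)$. Since $1/\theta\ge1$, the function $\rho=a^{1/\theta}$ is $C^1$. The pair $(\rho,u)$ satisfies \eqref{eq:euler} and all the entropy identities where $a>0$. It does so also at interior points where $a=0$, since the derivatives of $a$ vanish there. \qed

\begin{thebibliography}{99}

\bibitem{AC} F. Ancona and G. M. Coclite, On the attainable set for Temple class systems with boundary controls, \emph{SIAM J. Control Optim.} 43 (2005).

\bibitem{BC} G. Bastin and J.-M. Coron, \emph{Stability and Boundary Stabilization of 1-D Hyperbolic Systems}, Birkh\"auser, 2016.

\bibitem{BCHS} G. Bastin, J.-M. Coron, A. Hayat and P. Shang, Boundary feedback stabilization of hydraulic jumps, \emph{IFAC J. Syst. Control} 7 (2019).

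\bibitem{BrC} A. Bressan and G. M. Coclite, On the boundary control of systems of conservation laws, \emph{SIAM J. Control Optim.} 41 (2002).

\bibitem{Ch} G.-Q. Chen, Convergence of the Lax--Friedrichs scheme for isentropic gas dynamics (III), \emph{Acta Math. Sci.} 6 (1986).

\bibitem{CF} G.-Q. Chen and H. Frid, Decay of entropy solutions of nonlinear conservation laws, \emph{Arch. Ration. Mech. Anal.} 146 (1999).

\bibitem{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow, \emph{Comm. Pure Appl. Math.} 63 (2010).

\bibitem{CAB99} J.-M. Coron, B. d'Andr\'ea-Novel and G. Bastin, A Lyapunov approach to control irrigation canals modeled by Saint-Venant equations, \emph{Proc. European Control Conference}, Karlsruhe, 1999.

\bibitem{CAB07} J.-M. Coron, B. d'Andr\'ea-Novel and G. Bastin, A strict Lyapunov function for boundary control of hyperbolic systems of conservation laws, \emph{IEEE Trans. Automat. Control} 52 (2007).

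\bibitem{CEGGP} J.-M. Coron, S. Ervedoza, S. S. Ghoshal, O. Glass and V. Perrollaz, Dissipative boundary conditions for $2\times2$ hyperbolic systems of conservation laws for entropy solutions in BV, \emph{J. Differential Equations} 262 (2017).

\bibitem{Da} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{dH} J. de Halleux, C. Prieur, J.-M. Coron, B. d'Andr\'ea-Novel and G. Bastin, Boundary feedback control in networks of open channels, \emph{Automatica} 39 (2003).

\bibitem{Di} R. J. DiPerna, Convergence of the viscosity method for isentropic gas dynamics, \emph{Comm. Math. Phys.} 91 (1983).

\bibitem{DL} F. Dubois and P. LeFloch, Boundary conditions for nonlinear hyperbolic systems of conservation laws, \emph{J. Differential Equations} 71 (1988).

\bibitem{Gl} O. Glass, On the controllability of the 1-D isentropic Euler equation, \emph{J. Eur. Math. Soc.} 9 (2007).

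\bibitem{GL} J. M. Greenberg and T. Li, The effect of boundary damping for the quasilinear wave equation, \emph{J. Differential Equations} 52 (1984).

\bibitem{GuL} M. Gugat and G. Leugering, Global boundary controllability of the de St. Venant equations between steady states, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003).

\bibitem{HS} A. Hayat and P. Shang, Exponential stability of density-velocity systems with boundary conditions and source term for the $H^2$ norm, \emph{J. Math. Pures Appl.} 153 (2021).

\bibitem{LS} G. Leugering and E. J. P. G. Schmidt, On the modelling and stabilization of flows in networks of open canals, \emph{SIAM J. Control Optim.} 41 (2002).

\bibitem{LY} T. Li and W. Yu, \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}, Duke University Mathematics Series V, 1985.

\bibitem{LPS} P.-L. Lions, B. Perthame and P. E. Souganidis, Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates, \emph{Comm. Pure Appl. Math.} 49 (1996).

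\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, Kinetic formulation of the isentropic gas dynamics and $p$-systems, \emph{Comm. Math. Phys.} 163 (1994).

\bibitem{Mu} F. Murat, L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$, \emph{J. Math. Pures Appl.} 60 (1981).

\bibitem{PZ} R. Pan and K. Zhao, Initial boundary value problem for compressible Euler equations with damping, \emph{Indiana Univ. Math. J.} 57 (2008).

\bibitem{Pe} V. Perrollaz, Asymptotic stabilization of entropy solutions to scalar conservation laws through a stationary feedback law, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013).

\bibitem{Rod} C. Rodriguez, Networks of geometrically exact beams: well-posedness and stabilization, arXiv:2009.07183 (2020).

\bibitem{Sz} A. Szepessy, Measure-valued solutions of scalar conservation laws with boundary conditions, \emph{Arch. Ration. Mech. Anal.} 107 (1989).

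\end{thebibliography}

\end{document}
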